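\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Type II blow up at a prescribed speed]{Type II blow up at a prescribed speed for all energy supercritical semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study radial solutions of the focusing wave equation
$$\pa_{tt}u-\Delta u-|u|^{p-1}u=0$$
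in any dimension $d\ge3$ and for any real $p>1+\frac4{d-2}$. We show that the soliton $Q$ can be concentrated in finite time,
$$u(t,r)\sim\la(t)^{-\frac2{p-1}}Q\big(r/\la(t)\big),$$
at a speed $\la$ chosen in advance, with bounded norms below scaling. Every decreasing smooth function vanishing to infinite order at the blow up time $T$ is the speed of a $C^\infty$ solution. Any finite regularity is reached with $\la=(T-t)^\nu$, for all large real $\nu$. Type II blow up therefore requires neither $d\ge11$ nor the Joseph--Lundgren condition $p>p_{JL}$, and it can be arbitrarily fast. Conversely, for $p\ne p_{JL}$, if a smooth radial solution concentrates at a speed $\la\sim c(T-t)^\nu$ with $\nu>1$, then $p>p_{JL}$ and $\nu$ is one of the quantized exponents found by Collot. The proofs use the radius as the evolution variable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The semilinear wave equation}

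This paper concerns real valued radial solutions of
\begin{equation}\label{nlw}
(NLW)\qquad \pa_{tt}u-\Delta u-|u|^{p-1}u=0,\qquad x\in\RR^d,\quad r=|x|.
\end{equation}
Set
$$m:=\frac2{p-1},\qquad s_c:=\frac d2-m .$$
The transformation $u\mapsto\la^{-m}u(t/\la,x/\la)$ preserves both \eqref{nlw} and the norm of $\dot H^{s_c}\times\dot H^{s_c-1}$. Our only standing assumption is that the equation is energy supercritical:
\begin{equation}\label{super}
d\ge3,\qquad p>1+\frac4{d-2},\qquad\text{that is,}\quad s_c>1 .
\end{equation}
In this range there are two distinguished stationary states. One is the soliton $Q$, the positive radial solution of $\Delta Q+Q^p=0$ with $Q(0)=1$. The other is the singular state $c_\infty r^{-m}$, where $c_\infty^{p-1}=m(d-2-m)$. The soliton is asymptotic to the singular state at infinity. It oscillates around it exactly when $p$ is below the Joseph--Lundgren exponent \cite{JL}
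$$p_{JL}:=1+\frac4{d-4-2\sqrt{d-1}}\ \ \text{if } d\ge11,\qquad p_{JL}:=+\infty\ \ \text{if } d\le10 .$$

\subsection{Blow up for (NLW)}

A type I singularity grows at the self-similar rate $(T-t)^{-m}$. This is the only rate for subconformal powers, by the work of Merle and Zaag \cite{MZ}. It also occurs under \eqref{super}, see \cite{DS}, \cite{BMW}, \cite{DD}. In a type II singularity a soliton shrinks at a scale $\la(t)\ll T-t$.

For the energy critical equation in dimension $3$, Krieger, Schlag and Tataru \cite{KST} obtained a continuum of power speeds with limited regularity. The class of speeds was enlarged in \cite{KS} and \cite{DHKS}. Smooth examples are due to Hillairet and Rapha\"el \cite{HR} in dimension $4$, and to Kadar \cite{K} in dimension $3$. In \cite{K} the smooth solutions with one soliton have quantized speeds, and a continuum of speeds is reached with several solitons.

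In the supercritical case the critical norm of a radial blow up solution is unbounded in dimension $3$ \cite{DKM}, and type II refers to the boundedness of the norms below scaling. Such solutions were constructed by Collot \cite{C}, following the work of Merle, Rapha\"el and Rodnianski \cite{MRR} on the Schr\"odinger equation. With $\alpha$ defined in \eqref{numbers} below, \cite[Theorem 1.1]{C} assumes
\begin{equation}\label{collot}
d\ge11,\qquad p>p_{JL},\qquad p\ \text{an odd integer},\qquad s_c-\alpha\notin\mathbb N,
\end{equation}
and gives, for each integer $\ell>\alpha$, arbitrarily regular solutions concentrating $Q$ at a speed $\la\sim c(T-t)^{\ell/\alpha}$. Their data form a manifold of codimension $\ell-1$ \cite[Theorem 1.2]{C}. Ghoul, Ibrahim and Nguyen \cite{GIN} proved the analogous existence result for wave maps in dimensions $d\ge7$. For the Schr\"odinger equation, Li recently obtained a continuum of power speeds \cite{L1} and several bubbles \cite{L2}. All these constructions take place in the regime where the tail of the soliton does not oscillate.

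For the radial heat equation this restriction is a true obstruction. Type II solutions exist for $p>p_{JL}$ \cite{HV} and their rates are quantized \cite{M}, whereas Matano and Merle \cite{MM} exclude them, under mild assumptions, for supercritical $p<p_{JL}$. We show that the wave equation behaves differently. The exponent $p_{JL}$ plays no role in the existence of smooth type II blow up. It is only the threshold below which the speed of such a solution cannot be a power of $T-t$.

\subsection{Statement of the results}

The convergence of $Q$ to the singular state is governed by the numbers
\begin{equation}\label{numbers}
\mu:=\sqrt{(s_c-2)^2-(d-1)},\qquad \alpha:=s_c-1-\mu,\qquad a:=\re\alpha>0 .
\end{equation}
If $p\ge p_{JL}$ then $\mu\ge0$, with equality only at $p_{JL}$, and $a=\alpha>2$. If $p<p_{JL}$ then $\mu\in i(0,\infty)$ and $a=s_c-1$.

\begin{definition}[Admissible speeds]
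Let $\la\in C^\infty([0,T))$ be positive, with $\la(t)\to0$ as $t\uparrow T$. It is admissible of order $\nu\in(1,\infty)$ if
\begin{equation}\label{adm}
|\la^{(j)}|\le C_j\,\la^{1-\frac j\nu}\quad\text{on }[0,T),\ \text{for all } j\ge1 .
\end{equation}
It is admissible of order $\infty$ if this holds for every finite $\nu>1$.
\end{definition}

For instance, $(T-t)^\nu$ and $(T-t)^\nu(2+\sin\log(T-t))$ have order $\nu$. Every positive nonincreasing function which extends smoothly by $0$ beyond $T$ has order $\infty$, see Lemma \ref{lem:flat}.

\begin{theorem}[Type II blow up at a prescribed speed]\label{thm1}
Let $d$ and the real number $p$ satisfy \eqref{super}. Let $\la$ be admissible of order $\nu\in(1,\infty]$. Let $k$ be an integer with
$$2\le k<a\nu,$$
or let $k=\infty$ if $\nu=\infty$. Then there exist $t_0\in[0,T)$ and a radial solution of \eqref{nlw} on $[t_0,T)\times\RR^d$,
$$u(t,r)=\frac1{\la(t)^m}\big(Q+\varepsilon(t)\big)\Big(\frac r{\la(t)}\Big),$$
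with the following properties.

\noindent\emph{(i) Regularity:} outside any neighborhood of $(T,0)$, each space-time derivative of $u$ of order at most $k$ is essentially bounded by $Ce^{-r}$. In particular $(u,\pa_tu)(t)\in H^k\times H^{k-1}$, and $u$ is $C^\infty$ if $k=\infty$. If $p$ is an odd integer, $u$ is compactly supported in space.

\noindent\emph{(ii) Blow up speed:} $u(t,0)=\la(t)^{-m}$ on $[t_0,T)$, and $\|\varepsilon(t)\|_{L^\infty}\to0$ as $t\uparrow T$.

\noindent\emph{(iii) Convergence above scaling:} for all real $s$ with $s_c<s\le k$,
$$\lim_{t\uparrow T}\ \|\varepsilon(t)\|_{\dot H^s}+\la(t)^{s-s_c}\|\pa_tu(t)\|_{\dot H^{s-1}}=0 .$$

\noindent\emph{(iv) Boundedness below scaling:} for $1\le s<s_c$ with $s\le k$,
$$\sup_{t_0\le t<T}\|(u,\pa_tu)(t)\|_{\dot H^s\times\dot H^{s-1}}<+\infty .$$

\noindent\emph{(v) Critical norms:} if $k\ge s_c$ then, for some $c(d,p)>0$,
$$\|u(t)\|_{\dot H^{s_c}}=c(d,p)\sqrt{|\log\la(t)|}+O(1),\qquad \|\pa_tu(t)\|_{\dot H^{s_c-1}}=O(1).$$
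\end{theorem}

Our second result shows that for a power speed some limitation on $k$ is necessary, except at the exponents of \cite{C}.

\begin{theorem}[Quantization of the power speeds]\label{thm2}
Assume \eqref{super} and $p\ne p_{JL}$. Let $\nu>1$ and let $k\ge2$ be an integer with
$$k>k_*:=a(\nu-1)+s_c-\tfrac12 .$$
Let $u$ be a radial $C^k$ solution of \eqref{nlw} on $\{t_0\le t<T,\ |x|\le T-t\}$ such that
$$u(t,0)=(c+o(1))(T-t)^{-m\nu}\quad\text{as } t\uparrow T,\qquad c\ne0 .$$
Then $p>p_{JL}$, and $\nu=\ell/\alpha$ for an integer $\ell>\alpha$.
\end{theorem}

\noindent{\it Comments on Theorem \ref{thm1} and Theorem \ref{thm2}.}
\smallskip

\noindent{\it 1. On the assumptions.} Conclusions (iii)--(v) are those of \cite[Theorem 1.1]{C}, and none of the four conditions \eqref{collot} is needed. To our knowledge these are the first type II solutions of \eqref{nlw} for supercritical $p\le p_{JL}$, and so the first supercritical ones for $3\le d\le10$. For example, the equation $\pa_{tt}u-\Delta u=u^7$ on $\RR^3$ has a type II solution with $C_c^\infty$ data and $u(t,0)=e^{1/(T-t)}$. When $p$ is not an odd integer we give the solution a positive exponential tail, because the nonlinearity is not smooth at $u=0$.
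\smallskip

\noindent{\it 2. On the speeds.} By Lemma \ref{lem:flat} there are speeds of order $\infty$ below any positive continuous function on $[0,T)$. Hence the $L^\infty$ and $\dot H^{s_c}$ norms of a smooth solution can grow faster than any given continuous function, while all norms in (iv) stay bounded. For $p\ge p_{JL}$ one has $a>2$, so every power $\nu>1$ is allowed with $k=2$.
\smallskip

\noindent{\it 3. On quantization.} Theorem \ref{thm2} makes no assumption on the shape of $u$, only on its value at the origin. Under \eqref{collot}, it shows that the list of power speeds in \cite{C} is complete for smooth radial solutions. For $p<p_{JL}$ one has $k_*=a\nu+\frac12$, so the condition $k<a\nu$ in Theorem \ref{thm1} is close to optimal.
\smallskip

\noindent{\it 4. What is not obtained.} We prove no stability statement comparable to \cite[Theorem 1.2]{C}. For $\la=(T-t)^{\ell/\alpha}$, Theorem \ref{thm1} only gives $k<\ell$, so for the existence of smoother solutions at these speeds we rely on \cite{C}. Theorem \ref{thm2} leaves out $p=p_{JL}$.
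\medskip

\noindent{\bf Notations.} We write $Q_\la(r):=\la^{-m}Q(r/\la)$, $D:=r\pa_r$ and
$$b:=d-2-2m=2(s_c-1)>0,\qquad\text{so that}\quad\alpha=\tfrac b2-\mu .$$
We fix a smooth radial $\chi$ with $0\le\chi\le1$, $\chi=1$ for $r\le1$ and $\chi=0$ for $r\ge2$, and set $\chi_R:=\chi(\cdot/R)$. A \emph{triangle} is a set
$$\cT(t,r):=\{(t',r'):\ r'\ge0,\ |t'-t|+r'\le r\},$$
and its \emph{base} is the interval $[t-r,t+r]$. A radial function is $C^2$ on a triangle if it is $C^2$ on the corresponding subset of $\RR^{1+d}$. We write $f\simeq g$ for $f\lesssim g\lesssim f$.

When $p=p_{JL}$ some bounds carry a logarithm. \emph{In that case, from now on, $a$ denotes a fixed positive number slightly smaller than $\alpha$}, still satisfying $k<a\nu$ if $k$ is finite.

\subsection{Strategy of the proof}

\emph{(i) The radius as evolution variable.} We prescribe $u(t,0)=\la(t)^{-m}$ and solve
$$\pa_{rr}u+\frac{d-1}r\pa_ru-\pa_{tt}u+|u|^{p-1}u=0$$
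for increasing $r$. In this direction the equation is a damped \emph{defocusing} wave equation in one space dimension. Exchanging space and time is a classical device in one dimensional control theory, see for instance \cite{Z}. The linear problem with data at $r=0$ is the singular Cauchy problem for the Euler--Poisson--Darboux equation \cite{W}, and we treat it by Riemann's method \cite[Chapter V]{CH}.
\smallskip

\emph{(ii) The singular state attracts.} For the stationary equation, $r^mu=c_\infty$ is a sink as $r$ increases, for every $s_c>1$. We show that it remains so for time dependent solutions, in $L^\infty$ and with the same rate $r^{-a}$. If $\la$ varies slowly, $u$ follows $Q_{\la(t)}$ up to $r=R\la(t)$ with $R$ large. There it is close to the singular state, and it stays trapped. It does not matter whether the sink is a node or a focus.
\smallskip

\emph{(iii) Regularity.} Each time derivative costs $\la^{-1/\nu}$ at $r\simeq\la$, and the way from there to $r\simeq1$ gains $\la^a$. So $k$ derivatives stay bounded away from the origin if $k<a\nu$, also across the backward light cone of the singularity.
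\smallskip

\emph{(iv) Quantization.} If $\la\sim(T-t)^\nu$, a rescaling of $r^mu-c_\infty$ converges to an explicit solution of the linearized equation. The limit inherits the regularity of $u$ at the light cone, and this forces $\nu\alpha\in\mathbb N$. The link between quantization and the smoothness of a homogeneous wave across the cone is pointed out in \cite{K} for the critical equation.
\smallskip

Section \ref{sec:lin} contains the linear theory and Section \ref{sec:trap} the nonlinear estimates. Theorem \ref{thm1} is proved in Section \ref{sec:end} and Theorem \ref{thm2} in Section \ref{sec:quant}. Two appendices collect facts about $Q$ and about flat functions.

\section{The linearized dynamics in the radial direction}\label{sec:lin}

\subsection{The stationary states and their numerology}

To a radial function $u$ we associate
$$w:=r^mu-c_\infty .$$
One has $r^2\Delta=D^2+(d-2)D$ and $(p-1)c_\infty^{p-1}=\frac{b^2}4-\mu^2$. Hence for $r>0$ equation \eqref{nlw} reads
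\begin{equation}\label{eqw}
\cL w=-N(w),\qquad \cL:=\Big(D+\frac b2\Big)^2-\mu^2-r^2\pa_t^2,
\end{equation}
where
$$N(w):=|c_\infty+w|^{p-1}(c_\infty+w)-c_\infty^p-pc_\infty^{p-1}w .$$
The function $N$ is $C^1$ on $\RR$ and smooth for $w>-c_\infty$, and $|N(w)|\lesssim w^2$ on bounded sets. The soliton corresponds to $W(y):=y^mQ(y)-c_\infty$. The following known facts are proved in Appendix \ref{app:Q}.

\begin{lemma}[Asymptotics of the soliton]\label{lem:Q}
The function $Q$ is decreasing, and for all $\beta\in\mathbb N^d$ and $j\ge0$,
$$Q\simeq(1+y)^{-m},\qquad|\pa^\beta Q|\lesssim(1+y)^{-m-|\beta|},\qquad|D^jW|\lesssim\min(1,1/y)^a .$$
If $p\ne p_{JL}$, then $A:=\int_0^\infty y^\alpha N(W(y))\frac{dy}y$ is not zero.
\end{lemma}

\subsection{Inverting $\cL$ from the axis}

Let $P=P_{\mu-1/2}$ be the Legendre function. It is the smooth real solution on $[1,\infty)$ of
\begin{equation}\label{legendre}
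(z^2-1)P''+2zP'=\big(\mu^2-\tfrac14\big)P,\qquad P(1)=1 .
\end{equation}
For $\rho>0$ and $|\sigma|<1$ define
$$K(\sigma,\rho):=\frac12\,\rho^{\frac{b-1}2}\,P\Big(\frac{1+\rho^2-\sigma^2}{2\rho}\Big)\quad\text{if }|\sigma|+\rho\le1,$$
and $K:=0$ otherwise. Set
\begin{equation}\label{defG}
\cG F(t,r):=\int_0^1\!\int_{-1}^1K(\sigma,\rho)\,F(t+r\sigma,r\rho)\,d\sigma\,\frac{d\rho}\rho .
\end{equation}
This only involves the values of $F$ on $\cT(t,r)$. We denote by $\cL_0$, $K_0$, $\cG_0$ the same objects with $(b,\mu)$ replaced by $(d-2,\frac{d-2}2)$. Then $\cL_0=r^2(\Delta-\pa_t^2)$, and we put
\begin{equation}\label{defV}
\cV F(t,r):=\cG_0(r^2F)(t,r)=r^2\int_0^1\!\int_{-1}^1K_0(\sigma,\rho)F(t+r\sigma,r\rho)\,\rho\,d\sigma\,d\rho .
\end{equation}

\begin{lemma}[Size of the kernels]
One has
\begin{equation}\label{Kbound}
|K(\sigma,\rho)|\lesssim\rho^a(1-\sigma^2)^{-\frac12},\qquad|K_0(\sigma,\rho)|\lesssim(1-\sigma^2)^{-\frac12}.
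\end{equation}
If $p\ne p_{JL}$, there is $B\in\mathbb C\setminus\{0\}$, real when $p>p_{JL}$, such that for fixed $\sigma$
\begin{equation}\label{Kasym}
K(\sigma,\rho)=\re\big[B\rho^\alpha(1-\sigma^2)^{\mu-\frac12}\big]+o(\rho^a)\quad\text{as }\rho\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Infinity is a regular singular point of \eqref{legendre}, with exponents $-\frac12\pm\mu$. So $P=O(z^{-1/2}\log z)$ at infinity if $\mu=0$, and otherwise
$$P(z)=\re\big(B'z^{\mu-\frac12}\big)+o\big(z^{\re\mu-\frac12}\big).$$
If $\mu$ is imaginary, $B'\neq0$ because $P\not\equiv0$. If $\mu>0$, then $B'>0$ by Fatou's lemma and Laplace's formula
$$P(z)=\frac1\pi\int_0^\pi\big(z+\sqrt{z^2-1}\cos\varphi\big)^{\mu-\frac12}d\varphi .$$
This gives \eqref{Kasym}. In all cases $|P(z)|\lesssim z^{\frac b2-a-\frac12}$ on $[1,\infty)$, with $\frac b2-a\ge0$. Therefore
$$|K|\lesssim\rho^a(1+\rho^2-\sigma^2)^{\frac b2-a-\frac12}\lesssim\rho^a(1-\sigma^2)^{-\frac12}.$$
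The same computation applies to $K_0$, with $0$ in place of $a$.
\end{proof}

\begin{lemma}[Representation formulas]\label{lem:rep}
Let $\cT$ be a triangle.
\begin{itemize}
\item[(i)] If $w\in C^2(\cT\cap\{r>0\})$ and $w$, $Dw$, $\cL w$ are bounded, then $w=\cG\cL w$ for $r>0$.
\item[(ii)] If $v$ is radial and $C^2$ on $\cT$, and $v(t,0)=0$, then $v=\cV(\Delta v-\pa_t^2v)$.
\item[(iii)] If $F(t,r)$ is smooth on $\cT$, then $(\Delta-\pa_t^2)\cV F=F$ for $r>0$.
\end{itemize}
\end{lemma}

\begin{proof}
\underline{Step 1:} \emph{Functions vanishing near the axis.} With $\phi=r^{\frac{b+1}2}w$,
\begin{equation}\label{conj}
r^{\frac{b-3}2}\cL w=\pa_r^2\phi-\pa_t^2\phi-\frac{\mu^2-\frac14}{r^2}\phi .
\end{equation}
The function $z=\frac{r^2+r'^2-(t-t')^2}{2rr'}$ is symmetric in $(t,r)$ and $(t',r')$. It equals $1$ when $|t-t'|=|r-r'|$, and
$$r^2(z_r^2-z_t^2)=z^2-1,\qquad r^2(z_{rr}-z_{tt})=2z .$$
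By \eqref{legendre}, $P(z)$ is thus the Riemann function of the operator in \eqref{conj}. If $F$ vanishes near $r=0$, the unique solution of $\cL w=F$ which vanishes near $r=0$ is given by Riemann's formula
$$\phi(t,r)=\frac12\iint_{\cT(t,r)}P(z)\,r'^{\frac{b-3}2}F(t',r')\,dt'dr' .$$
With $t'=t+r\sigma$ and $r'=r\rho$, this is $w=\cG F$. The same holds for $\cL_0$ and $\cG_0$.

\underline{Step 2:} \emph{Removal of the cut-off.} For (i), apply Step 1 to $(1-\chi_\epsilon)w$. The function $\cL(\chi_\epsilon w)$ is bounded uniformly in $\epsilon$ and supported in $r\le2\epsilon$. By \eqref{Kbound} its image under $\cG$ is $O((\epsilon/r)^a)$, and we let $\epsilon\to0$. For (ii), $\cL_0(\chi_\epsilon v)$ is $O(r)$ and supported in $r\le2\epsilon$, so its image under $\cG_0$ is $O(\epsilon)$. For (iii), $\cV((1-\chi_\epsilon)F)\to\cV F$ uniformly, and we pass to the limit in the sense of distributions.
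\end{proof}

\subsection{The Cauchy problem with data on the axis}

Let $\cM f(t,r)$ be the average of $f(t+r\omega_1)$ over $\omega\in\mathbb S^{d-1}$. As an average of plane waves, it is a radial free wave, and it equals $f$ on the axis. By Lemma \ref{lem:rep}, a radial $C^2$ solution of \eqref{nlw} on a triangle, with $f=u(\cdot,0)$, satisfies both
\begin{align}
u&=\cM f-\cV(|u|^{p-1}u),\label{volterra}\\
w&=-\cG N(w).\label{duhamel}
\end{align}
On a triangle or on a strip $\RR\times[0,R]$, write $[F](r):=\sup_t|F(t,r)|$. From \eqref{Kbound},
\begin{equation}\label{gron}
[\cM f](r)\le\sup|f|,\qquad[\cV F](r)\le C\int_0^r[F](r')\,r'dr' .
\end{equation}
Let $C_b^\infty(\RR)$ be the space of functions which are bounded together with all their derivatives.

\begin{lemma}[Existence for a truncated nonlinearity]\label{lem:exist}
Let $f,g\in C_b^\infty(\RR)$. There is a smooth radial solution of $\pa_{tt}u-\Delta u=g(u)$ on $\RR^{1+d}$ with $u(\cdot,0)=f$. It is Lipschitz on each strip $r\le R$.
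\end{lemma}

\begin{proof}
The formulas for $\cM$ and $\cV$ make sense for $r\in[-R,R]$. Let $u_0=0$ and $u_{n+1}=\cM f-\cV g(u_n)$. These functions are smooth, and they are even in $r$ because $K_0$ is even in $\sigma$. By \eqref{gron}, $[u_{n+1}-u_n](r)\le C(Cr^2)^n/n!$, so they converge uniformly. Suppose their $(t,r)$ derivatives of order less than $j$ are bounded uniformly in $n$. Differentiating \eqref{defV} gives
$$[\nabla^j_{t,r}u_{n+1}](r)\le C_j+C_j\int_0^r[\nabla^j_{t,r}u_n](r')\,r'dr',$$
so $[\nabla_{t,r}^ju_n](r)\le C_je^{C_jr^2}$ for all $n$. The limit is therefore smooth and even in $r$, hence smooth in $(t,x)$. It solves the equation by Lemma \ref{lem:rep} (iii).
\end{proof}

\section{The trapped regime}\label{sec:trap}

Given a positive function $\la$ and a constant $R\ge2$, we call $\{r\le R\la(t)\}$ the \emph{core} and its complement the \emph{outer zone}. We use \eqref{volterra} in the core and \eqref{duhamel} in the outer zone.

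\subsection{The bootstrap}

The distance to the singular state is measured by
$$h(t,r):=\min\Big(1,\ \frac1r\max_{|t'-t|\le r}\la(t')\Big).$$
If $\la$ is $\delta$-Lipschitz with $\delta\le1/R$, then
\begin{equation}\label{houter}
h\le\frac{\la(t)}r+\delta<\frac2R\quad\text{in the outer zone}.
\end{equation}

\begin{proposition}[Trapping near the soliton]\label{pr:trap}
There is $C_0=C_0(d,p)$ such that for every $\epsilon\in(0,\frac12]$ there is $\delta>0$ with the following property. Let $u$ be a radial $C^2$ solution of \eqref{nlw} on a triangle $\cT$. Let $\la$ be a positive $\delta$-Lipschitz function on the base of $\cT$, with $|\la(t)^mu(t,0)-1|\le\delta$ there. Then on $\cT$
\begin{equation}\label{trap}
\Big|\frac{u(t,r)}{Q_{\la(t)}(r)}-1\Big|\le\epsilon,\qquad|w|\le C_0h^a .
\end{equation}
\end{proposition}

\begin{proof}
We choose $C_0$, then $R$ large, then $\delta\le\frac1{2R}$ small.

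\underline{Step 1:} \emph{The core.} Let $(t_1,r_1)\in\cT$ lie in the core. The statement is scale invariant, so we may assume $\la(t_1)=1$. Then $r_1\le R$, and $|u(t,0)-1|\le CR\delta$ on the base of $\cT(t_1,r_1)$. Subtract the identities \eqref{volterra} for $u$ and for $Q$. As long as $|u|\le2$, \eqref{gron} and Gronwall's lemma give $[u-Q](r)\le C(R)\delta$. Since $0<Q\le1$, for small $\delta$ this holds on all of $\cT(t_1,r_1)$, by continuity in $r$. As $Q\ge Q(R)$ there, a further reduction of $\delta$ yields
$$|u/Q_{\la(t)}-1|\le\min(\epsilon,R^{-a})\quad\text{in the core}.$$
With Lemma \ref{lem:Q} we deduce that in the core
\begin{equation}\label{corew}
|w|\le|W(r/\la(t))|+CR^{-a}\le C_1h^a,
\end{equation}
where $C_1$ depends only on $d$ and $p$.

\underline{Step 2:} \emph{The outer zone.} Assume that $|w|\le2C_0h^a$ on $\cT\cap\{r\le r_*\}$. By \eqref{houter}, $|w|\le c_\infty/2$ in the outer part of this set if $R$ is large. Together with \eqref{corew}, this gives $|N(w)|\le C(d,p)w^2$ on the whole set.

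Let $(t,r)$ be an outer point with $r\le r_*$, and write $h=h(t,r)<1$. On the support of $K$, the base of $\cT(t+r\sigma,r\rho)$ is contained in that of $\cT(t,r)$. So $h(t+r\sigma,r\rho)\le h/\rho$. For $\vartheta>0$,
$$\int_0^\infty\rho^a\min\Big(\vartheta,\frac h\rho\Big)^{2a}\frac{d\rho}\rho=\frac2a\,\vartheta^ah^a .$$
Insert \eqref{Kbound} in \eqref{duhamel}. Using this identity with $\vartheta=1$ for the core and $\vartheta=2/R$ for the outer zone, we find
$$|w(t,r)|\le C_2\big(C_1^2+4C_0^2(2/R)^a\big)h^a,\qquad C_2=C_2(d,p).$$
Take $C_0:=C_1+2C_2C_1^2$, and $R$ so large that $4C_2C_0(2/R)^a\le\frac12$. Then $|w|\le C_0h^a$ on $\cT\cap\{r\le r_*\}$. The assumption holds for small $r_*$ by \eqref{corew}. By continuity, $|w|\le C_0h^a$ on $\cT$.

Finally, in the outer zone both $w$ and $W(r/\la(t))$ are $O(R^{-a})$, and $u/Q_\la=(c_\infty+w)/(c_\infty+W(r/\la))$. This gives the first bound in \eqref{trap} for $R$ large depending on $\epsilon$.
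\end{proof}

\subsection{Control of the derivatives}

\begin{lemma}[Absorption]\label{lem:abs}
Let $0<\kappa<a$. There is $\epsilon_0=\epsilon_0(d,p,\kappa)>0$ such that the following holds for all $\gamma\ge-\kappa$. If on a triangle $r^{-\gamma}e$ is bounded, $e=\cG F$ and $|F|\le\epsilon_0|e|+Mr^\gamma$, then $|e|\le\epsilon_0^{-1}Mr^\gamma$.
\end{lemma}

\begin{proof}
By \eqref{Kbound}, $\iint|K|\rho^{\gamma}\,d\sigma\frac{d\rho}\rho\le\frac C{a-\kappa}=:\frac1{2\epsilon_0}$. Hence $X:=\sup r^{-\gamma}|e|$ satisfies $X\le\frac X2+\frac M{2\epsilon_0}$.
\end{proof}

The next proposition is the main estimate. Its constants do not depend on $\inf\la$. We write
$$\bar r:=r+\la(t).$$

\begin{proposition}[Uniform bounds for slowly varying scales]\label{pr:main}
Let $0<\kappa<a$. There is $\delta=\delta(d,p,\kappa)\in(0,1)$ with the following property. Let $\la:\RR\to(0,1]$ be smooth, constant near $-\infty$ and near $+\infty$, with $|\la'|\le\delta$.
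\begin{itemize}
\item[(i)] There is a smooth radial solution $u$ of \eqref{nlw} on $\RR\times\{r\le8\}$ with $u(t,0)=\la(t)^{-m}$ and $\frac12\le u/Q_{\la(t)}\le\frac32$.
\item[(ii)] Let $k\ge2$ be an integer and $0<\theta<1$, with $k\theta\le\kappa$. Assume
\begin{equation}\label{Aj}
|\la^{(j)}|\le A_j\la^{1-j\theta}\quad\text{for all } j\ge1,
\end{equation}
and set $\eta:=1-\theta$. Then for $r\le5$
\begin{equation}\label{main}
\begin{aligned}
|\pa_x^\beta(u-Q_{\la(t)})|&\le C\,\bar r^{\,-m-|\beta|+\eta}&&\text{for }|\beta|\le k,\\
|\pa_t^j\pa_x^\beta u|&\le C\,\bar r^{\,-m-j-|\beta|+\eta}&&\text{for } j\ge1,\ j+|\beta|\le k,
\end{aligned}
\end{equation}
where $C$ depends only on $d,p,\kappa,k,\theta$ and $(A_j)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $I\subset[-\frac{c_\infty}2,\frac{c_\infty}2]$ be an interval around $0$ on which $|N'|\le\epsilon_0$. Fix $R\ge2$ so large that $I$ contains $\pm C_0(2/R)^a$ and all the values $W(y)$, $y\ge R$. Take $\delta\le\frac1{2R}$ so small that Proposition \ref{pr:trap} applies with $\epsilon=\frac12$. By \eqref{houter}, whenever \eqref{trap} holds,
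\begin{equation}\label{inI}
w\in I\quad\text{and}\quad W(r/\la(t))\in I\quad\text{in the outer zone}.
\end{equation}

\underline{Step 1:} \emph{Existence.} For $r\le8$ the values $Q_{\la(t)}(r)$ lie in an interval $[c_1,c_2]\subset(0,\infty)$. Choose $g\in C_b^\infty$ with $g(u)=u^p$ on $[c_1/4,2c_2]$, and apply Lemma \ref{lem:exist} with $f=\la^{-m}$. Suppose that $u\in[c_1/4,2c_2]$ on a strip $r\le r_*\le8$. Then $u$ solves \eqref{nlw} there, and \eqref{trap} gives $u\in[c_1/2,3c_2/2]$. Since $u$ is Lipschitz, a continuity argument reaches $r_*=8$. This proves (i). In particular $u\simeq\bar r^{\,-m}$.

\underline{Step 2:} \emph{Time derivatives in the core.} Fix a core point $(t_1,r_1)$ and let $\la_1=\la(t_1)$. Consider
$$\tilde u(\tau,y):=\la_1^mu(t_1+\la_1\tau,\la_1y)\quad\text{on }\cT(0,r_1/\la_1).$$
On the base of this triangle $\frac12\le\la/\la_1\le\frac32$. Hence $\tilde u$ stays in a fixed compact subset of $(0,\infty)$, and \eqref{Aj} gives $|\pa_\tau^j\tilde u(\tau,0)|\lesssim\la_1^{j\eta}$ for all $j$.

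Differentiate \eqref{volterra} $j$ times in $\tau$. The derivative $\pa_\tau^j(\tilde u^p)$ is $p\tilde u^{p-1}\pa_\tau^j\tilde u$ plus bounded multiples of products of lower derivatives, whose orders add up to $j$. Induction on $j$, \eqref{gron} and Gronwall's lemma give $|\pa_\tau^j\tilde u|\lesssim\la_1^{j\eta}$. Thus in the core, for all $j\ge1$,
\begin{equation}\label{coret}
|\pa_t^ju|+\la^2|\pa_t^j(u^p)|\lesssim\la^{-m-j\theta},\qquad|\pa_t^jw|+|\pa_t^jN(w)|\lesssim r^{-j\theta}.
\end{equation}
The second bound follows from the first because $r\le R\la$ and $mp=m+2$.

Next, $v(y):=\tilde u(0,y)-Q(y)$ vanishes at $y=0$ and satisfies
$$|\Delta v|=|\pa_\tau^2\tilde u-\tilde u^p+Q^p|\lesssim\la_1^{2\eta}+|v| .$$
Regard $v$ as a time independent function. Lemma \ref{lem:rep} (ii), \eqref{gron} and Gronwall's lemma give $|v|\lesssim y^2\la_1^{2\eta}$. So in the core
\begin{equation}\label{core0}
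|u-Q_\la|\lesssim\la^{-m+2\eta},\qquad|w-W(r/\la)|\lesssim r^{2\eta}.
\end{equation}

\underline{Step 3:} \emph{Time derivatives in the outer zone.} We claim that for $r\le8$
\begin{equation}\label{outert}
|\pa_t^jw|\lesssim r^{-j\theta},\qquad1\le j\le k .
\end{equation}
Assume this for the orders less than $j$. Differentiating \eqref{duhamel} gives $\pa_t^jw=-\cG\pa_t^jN(w)$. By \eqref{inI}, the chain rule and the induction hypothesis,
$$|\pa_t^jN(w)|\le\epsilon_0|\pa_t^jw|+Cr^{-j\theta}$$
in the outer zone. The same bound holds in the core by \eqref{coret}. On each triangle $r^{j\theta}\pa_t^jw$ is bounded, since $u$ is smooth. Lemma \ref{lem:abs} with $\gamma=-j\theta\ge-\kappa$ proves \eqref{outert}.

Now fix $t_1$ and consider the time independent function $e(r):=w(t_1,r)-W(r/\la_1)$. By \eqref{eqw},
$$\cL e=r^2\pa_t^2w(t_1,r)-N(w(t_1,r))+N(W(r/\la_1)).$$
From \eqref{outert} with $j=2$, \eqref{inI} and \eqref{core0}, we get $|\cL e|\le\epsilon_0|e|+Cr^{2\eta}$. Also, $r^{-2\eta}e$ is bounded by \eqref{core0}. Lemmas \ref{lem:rep} (i) and \ref{lem:abs} give $|e|\lesssim r^{2\eta}$.

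Since $\bar r\le9$ and $j\theta=j-j\eta$, Steps 2 and 3 imply, for $r\le8$,
\begin{equation}\label{puret}
|u-Q_\la|\lesssim\bar r^{\,-m+\eta},\qquad|\pa_t^ju|\lesssim\bar r^{\,-m-j+\eta}\quad(1\le j\le k).
\end{equation}
In the core the second bound holds for all $j\ge1$.

\underline{Step 4:} \emph{Space derivatives.} Fix $(t_1,r_1)$ with $r_1\le5$, and let $l:=\max(r_1,\la_1)$. Set
$$\tilde Q(y):=l^mQ_{\la_1}(ly),\qquad E(\tau,y):=l^mu(t_1+l\tau,ly)-\tilde Q(y),$$
so that
\begin{equation}\label{eqE}
\Delta E=\pa_\tau^2E-\big((\tilde Q+E)^p-\tilde Q^p\big).
\end{equation}
We must show that the derivatives of $E$ of order at most $k$ are $O(l^\eta)$ at $(0,r_1/l)$. On the sets used below, $\tilde Q$ and $\tilde Q+E$ stay in a fixed compact subset of $(0,\infty)$, and all derivatives of $\tilde Q$ are uniformly bounded. So a derivative of the last term in \eqref{eqE} is $O(l^\eta)$ once $E$ and the derivatives of $E$ which occur in it are.

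\emph{Case $r_1\le\la_1$.} The set $\{\tau=0,\ |y|\le2\}$ lies in the core. There $\pa_\tau^jE=O(l^\eta)$ for all $j\ge0$, by \eqref{puret}. For concentric balls $\mathcal B'\Subset\mathcal B$ one has the interior elliptic estimate
$$\|v\|_{C^{n+1}(\mathcal B')}\lesssim\|v\|_{C^0(\mathcal B)}+\|\Delta v\|_{C^n(\mathcal B)} .$$
Apply it to $v=\pa_\tau^jE(0,\cdot)$ and use \eqref{eqE}. By induction on $n$, $\|\pa_\tau^jE(0,\cdot)\|_{C^n}\lesssim l^\eta$ on the ball $|y|\le1+2^{-n}$, for all $j$.

\emph{Case $r_1>\la_1$.} We work on the square $S=\{|\tau|+|y-1|\le\frac12\}$, where $y$ is the radial variable. On $S$ one has $r\le8$ and $\bar r\simeq l$. By \eqref{puret}, $\pa_\tau^jE=O(l^\eta)$ on $S$ for $1\le j\le k$. The same holds for $j=0$, by integration from $\tau=0$.

Let $j\le k-1$ and $\psi:=y^{\frac{d-1}2}\pa_\tau^jE$. By \eqref{eqE}, the functions $\psi$, $\psi_\tau$ and
$$\psi_{yy}-\psi_{\tau\tau}=(\pa_y\mp\pa_\tau)(\psi_y\pm\psi_\tau)$$
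are $O(l^\eta)$. Hence $\psi_y$ varies by $O(l^\eta)$ along any characteristic segment in $S$. Any two points of $S$ are joined by two such segments. By the mean value theorem, $\psi_y=O(l^\eta)$ at some point of $S\cap\{\tau=0\}$, and therefore on all of $S$. We have now bounded $\pa_\tau^j\pa_y^iE$ for $i\le1$ and $i+j\le k$. For $i\ge2$, solve \eqref{eqE} for $\pa_y^2E$ and argue by induction on $i$.
\end{proof}

\section{End of the proof of Theorem \ref{thm1}}\label{sec:end}

\subsection{Construction of the blow up solution}

If $k$ is finite we may assume that $\nu$ is finite, and we take $\theta=1/\nu$ and $\kappa=k/\nu$. If $k=\infty$ we take $\kappa=a/2$. We then apply Proposition \ref{pr:main} (ii) for every finite $k'\ge2$, with $\theta=\min(\frac12,\kappa/k')$. The constant $\delta$ depends only on $\kappa$, so the solutions below do not depend on $k'$.

\underline{Step 1:} \emph{Regularization of the speed.} By \eqref{adm}, $\la'(t)\to0$ as $t\uparrow T$. Pick $t_1<T$ such that $\la\le\frac12$ and $|\la'|\le\delta$ on $[t_1,T)$. Let $\varphi:(-\infty,T)\to[t_1,T)$ be smooth, constant near $-\infty$ and equal to the identity near $T$, with $0\le\varphi'\le1$. We replace $\la$ by $\la\circ\varphi$. This does not change $\la$ near $T$, and \eqref{Aj} holds on $(-\infty,T)$. We set $\la=0$ on $[T,\infty)$.

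Let $\Theta$ be smooth, with $0\le\Theta'\le1$, $\Theta(z)=\frac32$ for $z\le1$ and $\Theta(z)=z$ for $z\ge2$. For $n\ge2$ put
$$\la_n:=\tfrac1n\Theta(n\la).$$
This function is smooth on $\RR$, takes values in $(0,1]$, is constant near $\pm\infty$, and satisfies $|\la_n'|\le\delta$. Where $1\le n\la\le2$, the chain rule bounds $|\la_n^{(j)}|$ by $C_j\sum_{i=1}^jn^{i-1}\la^{i-j\theta}\lesssim\la_n^{1-j\theta}$. Elsewhere $\la_n$ is locally constant or equal to $\la$. So $\la_n$ satisfies \eqref{Aj} uniformly in $n$.

\underline{Step 2:} \emph{Passage to the limit.} Let $u_n$ be given by Proposition \ref{pr:main} for $\la_n$. On a compact subset of $(-\infty,T)$ one has $\la_n=\la$ for large $n$. By \eqref{main} and Ascoli's theorem, a subsequence of $u_n$ converges in $C^1_{loc}$ on $(-\infty,T)\times\{r\le5\}$ to a radial solution $U$ of \eqref{nlw}. It satisfies $U(t,0)=\la(t)^{-m}$, $U\simeq\bar r^{\,-m}$ and \eqref{main}. For finite $k$, the bounds on derivatives of order $k$ hold almost everywhere. Those with $j\le1$ hold for every $t$ and almost every $x$.

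\underline{Step 3:} \emph{Localization.} Let $g=0$ if $p$ is an odd integer, and $g=r^{-\frac{d-1}2}e^{-r}$ otherwise. For $t_0<T$ consider on $\{r\ge1\}$ the data
$$\big(\chi_2U(t_0)+(1-\chi_2)g,\ \chi_2\pa_tU(t_0)\big).$$
In terms of $\phi=r^{\frac{d-1}2}u$, equation \eqref{nlw} becomes
$$\phi_{tt}-\phi_{rr}=-\frac{(d-1)(d-3)}{4r^2}\phi+r^{-\frac{(d-1)(p-1)}2}|\phi|^{p-1}\phi .$$
By Step 2, the data $(\phi_0,\phi_1)$ and their derivatives up to the orders $(k,k-1)$ are $O(e^{-r})$, uniformly in $t_0$. If $g\neq0$ one also has $e^r\phi_0\ge2c>0$, uniformly in $t_0$.

We solve on $\{0\le t-t_0\le\tau_*,\ r\ge1+t-t_0\}$ by d'Alembert's formula. For some $\tau_*\in(0,\frac14]$ independent of $t_0$, it defines a contraction on a ball for the norm $\sup e^r|\phi|$. If $g\ne0$, we intersect this ball with $\{e^r\phi\ge c\}$. In both cases the $i$-th derivative of the nonlinearity, evaluated at $\phi$, is $O(e^{(i-1)r})$. Differentiating the formula and using Gronwall's lemma, we find that all derivatives of $\phi$ of order at most $k$ are $O(e^{-r})$ on the same time interval.

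Choose $t_0>T-\tau_*$ so close to $T$ that $\la$ was not modified on $[t_0,T)$. By finite speed of propagation, this exterior solution equals $U$ for $\frac54\le r\le\frac74$. We define $u$ as $U$ for $r\le\frac32$ and as the exterior solution for $r\ge\frac32$. Then $u$ solves \eqref{nlw} on $[t_0,T)\times\RR^d$ and satisfies \eqref{main} for $r\le2$. Its derivatives of order at most $k$ are $O(e^{-r})$ for $r\ge1$. If $g=0$ it is supported in $r\le5$. This proves (i). Since
$$\|\varepsilon(t)\|_{L^\infty}=\la^m\|u-Q_\la\|_{L^\infty}\lesssim\la^\eta+\la^m,$$
it also proves (ii).

\subsection{Behavior of the Sobolev norms}

Let $v$ be supported in $r\le2$, with $|\pa^\beta v|\lesssim\bar r^{\,\gamma-|\beta|}$ for $|\beta|\le n$. Split $v$ by the partition of unity $\chi_\la+\sum_{i\ge1}(\chi_{2^i\la}-\chi_{2^{i-1}\la})$, and interpolate each piece between $L^2$ and $\dot H^n$. This gives
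\begin{equation}\label{dyadic}
\|v\|_{\dot H^s}\lesssim\sum_{i\ge0,\ 2^i\la\le4}(2^i\la)^{\frac d2+\gamma-s},\qquad0\le s\le n .
\end{equation}
Apply this to $\chi(u-Q_\la)$ and to $\chi\pa_tu$, using \eqref{main}. The pair $(1-\chi)(u,\pa_tu)$ is bounded in $H^k\times H^{k-1}$. Hence, for $1\le s\le k$,
\begin{equation}\label{rem}
\|u-\chi Q_\la\|_{\dot H^s}+\|\pa_tu\|_{\dot H^{s-1}}\lesssim1+\la^{s_c+\frac\eta2-s}.
\end{equation}
For $s<s_c$, \eqref{dyadic} and Lemma \ref{lem:Q} give $\|\chi Q_\la\|_{\dot H^s}\lesssim1$, and (iv) follows. For $s>s_c$, a dyadic decomposition of $\{r\ge1\}$ gives $\|(1-\chi)Q_\la\|_{\dot H^s}\lesssim\sum_{i\ge0}2^{i(s_c-s)}\lesssim1$. Since $\|\varepsilon\|_{\dot H^s}=\la^{s-s_c}\|u-Q_\la\|_{\dot H^s}$, (iii) follows from \eqref{rem}.

For (v), write
$$\chi Q_\la=c_\infty(\chi-\chi_\la)r^{-m}+v,\qquad v:=\chi_\la Q_\la+(\chi-\chi_\la)r^{-m}W(r/\la).$$
By Lemma \ref{lem:Q}, $|\pa^\beta v|\lesssim\la^a\bar r^{\,-m-a-|\beta|}$. So $\|v\|_{\dot H^{s_c}}\lesssim1$ by \eqref{dyadic}. Write the Fourier transform of $\chi r^{-m}$ as $|\xi|^{m-d}H(|\xi|)$. Then $H(z)=O(z^{d-m})$ at $0$, because $\chi r^{-m}\in L^1$. Moreover $H$ converges rapidly at infinity to a constant $H_\infty>0$, because the transform of $r^{-m}$ is $H_\infty|\xi|^{m-d}$ and that of $(1-\chi)r^{-m}$ decays rapidly. Therefore
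$$\|(\chi-\chi_\la)r^{-m}\|_{\dot H^{s_c}}^2=c_d\int_0^\infty|H(z)-H(\la z)|^2\frac{dz}z=c_dH_\infty^2|\log\la|+O(1).$$
With \eqref{rem} for $s=s_c$, this proves (v) and ends the proof of Theorem \ref{thm1}.\qed

\section{Quantization of the power speeds}\label{sec:quant}

We now prove Theorem \ref{thm2}. We change $t$ into $T-t$, so that $u$ is $C^k$ for $0\le r\le t$ and $t>0$ small. As $\nu\ne1$, a change of sign and a rescaling reduce us to $c=1$.

For $r<t$ the base of $\cT(t,r)$ lies in $(0,2t)$. Thus Proposition \ref{pr:trap} applies on this triangle with $\la(t)=t^\nu$, and with $\delta$ as small as we like when $t$ is small. We obtain, for $0\le r\le t$,
\begin{equation}\label{apriori}
|w(t,r)|\lesssim\min(1,t^\nu/r)^a,\qquad\text{and}\quad\lim_{t\to0}w(t,t^\nu y)=W(y)\ \text{ for each } y>0 .
\end{equation}

\subsection{The limit in the self-similar zone}

Fix a sequence $\epsilon_n\downarrow0$ such that $\epsilon_n^{(\nu-1)\alpha}=\epsilon_n^{(\nu-1)a}$. If $\alpha$ is real this is no restriction. Otherwise a suitable geometric sequence will do.

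\begin{lemma}[Self-similar limit]\label{lem:limit}
For $0<r<t$,
$$\lim_{n\to\infty}\frac{w(\epsilon_nt,\epsilon_nr)}{\epsilon_n^{(\nu-1)a}}=-\re\Big[AB\,r^{-\alpha}\int_{-1}^1(t+r\sigma)^{\nu\alpha}(1-\sigma^2)^{\mu-\frac12}d\sigma\Big].$$
\end{lemma}

\begin{proof}
Let $t_\sigma=t+r\sigma$. In \eqref{duhamel} we substitute $\rho=y\,\epsilon_n^{\nu-1}t_\sigma^\nu/r$ and find
$$w(\epsilon_nt,\epsilon_nr)=-\int_{-1}^1\!\int_0^\infty K\Big(\sigma,\frac{y\epsilon_n^{\nu-1}t_\sigma^\nu}r\Big)\,N\Big(w\big(\epsilon_nt_\sigma,(\epsilon_nt_\sigma)^\nu y\big)\Big)\frac{dy}y\,d\sigma,$$
the integrand being zero outside the support of $K$. Divide by $\epsilon_n^{(\nu-1)a}$. By \eqref{Kbound} and \eqref{apriori}, the integrand is dominated by $Cy^a\min(1,1/y)^{2a}(1-\sigma^2)^{-1/2}$. By \eqref{Kasym} and \eqref{apriori}, it converges pointwise to
$$\re\big[By^\alpha t_\sigma^{\nu\alpha}r^{-\alpha}(1-\sigma^2)^{\mu-\frac12}\big]N(W(y)).$$
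Dominated convergence and the definition of $A$ give the result.
\end{proof}

\subsection{Uniform regularity at the light cone}

We use the null coordinates $\xi=t-r$, $\zeta=t+r$ on the region $0\le\xi\le\zeta/2$, $0<\zeta\le\zeta_0$, where $r\simeq t\simeq\zeta$. Let $\phi(\xi,\zeta):=r^{\frac{b+1}2}w$. Note that $k_*=(\nu-1)a+\frac{b+1}2$.

\begin{lemma}[Transversal derivatives]\label{lem:cone}
For $\zeta_0$ small, $|\pa_\xi^k\phi|\lesssim\zeta^{k_*-k}$ on this region.
\end{lemma}

\begin{proof}
Let $n_j(\zeta):=\sup_{0\le\xi\le\zeta/2}|\pa_\xi^j\phi(\xi,\zeta)|$. For $j\le k$ this is a continuous function on $(0,\zeta_0]$. By \eqref{apriori}, $n_0\lesssim\zeta^{k_*}$, and $|w|\le c_\infty/2$ if $\zeta_0$ is small. By \eqref{eqw} and \eqref{conj},
$$4\pa_\zeta\pa_\xi\phi=F:=r^{\frac{b-3}2}G(w),\qquad G(w):=N(w)-\big(\mu^2-\tfrac14\big)w .$$
The function $G$ is smooth on $[-\frac{c_\infty}2,\frac{c_\infty}2]$ and vanishes at $0$. So Moser's inequality $\|G(v)\|_{C^{k-1}}\lesssim\|v\|_{C^{k-1}}$ holds for functions $v$ on $[0,\frac12]$ with $|v|\le c_\infty/2$. We apply it after rescaling $[0,\zeta/2]$ to $[0,\frac12]$, and then interpolate between $n_0$ and $n_k$. For any $\vartheta>0$ this gives
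$$|\pa_\xi^{k-1}F|\le C\sum_{j=0}^{k-1}\zeta^{j-k-1}n_j(\zeta)\le\frac{\vartheta\,n_k(\zeta)+C_\vartheta\zeta^{k_*-k}}\zeta .$$
For fixed $\xi\le\zeta/2$, the segment from $(\xi,\zeta)$ to $(\xi,\zeta_0)$ stays in the region. Integrate the equation along it and differentiate $k-1$ times in $\xi$. We get
$$n_k(\zeta)\le n_k(\zeta_0)+\int_\zeta^{\zeta_0}\big(\vartheta\,n_k(\zeta')+C_\vartheta\zeta'^{\,k_*-k}\big)\frac{d\zeta'}{\zeta'} .$$
With $\vartheta=(k-k_*)/2$, Gronwall's lemma yields $n_k\lesssim\zeta^{k_*-k}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm2}}

Put $\ell:=\nu\alpha\in\mathbb C$, and note that $\re(\ell+\mu+\frac12)=k_*$. Apply Lemma \ref{lem:limit} at $t=\frac{1+\xi}2$, $r=\frac{1-\xi}2$, and set $\sigma=2s-1$. The functions $\xi\mapsto\epsilon_n^{-k_*}\phi(\epsilon_n\xi,\epsilon_n)$ are uniformly bounded, and they converge pointwise on $(0,\frac12)$ to
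$$\phi_\infty(\xi)=\re\big[A'(1-\xi)^{\mu+\frac12}J(\xi)\big],\qquad J(\xi):=\int_0^1\big(\xi+(1-\xi)s\big)^\ell\big(s(1-s)\big)^{\mu-\frac12}ds .$$
Here $A'\ne0$ because $AB\neq0$, and $A'$ is real if $p>p_{JL}$. By Lemma \ref{lem:cone} their $k$-th derivatives are uniformly bounded. Hence
\begin{equation}\label{bounded}
\pa_\xi^k\phi_\infty\in L^\infty(0,\tfrac12).
\end{equation}

Let $\pi_j:=\ell(\ell-1)\cdots(\ell-j+1)$. Then
$$J^{(j)}(\xi)=\pi_j\int_0^1\big(\xi+(1-\xi)s\big)^{\ell-j}s^{\mu-\frac12}(1-s)^{j+\mu-\frac12}ds,$$
and $\xi+(1-\xi)s\simeq\xi+s$. For $j<k$ this gives, as $\xi\to0$,
$$|J^{(j)}(\xi)|\lesssim(1+\xi^{k_*-j})|\log\xi|=o(\xi^{k_*-k}).$$
For $j=k$, substitute $s=\xi s'$. Since $k>k_*$, dominated convergence gives
$$\lim_{\xi\to0}\frac{J^{(k)}(\xi)}{\xi^{\ell+\mu+\frac12-k}}=\pi_k\int_0^\infty(1+s')^{\ell-k}s'^{\,\mu-\frac12}ds'=\pi_k\frac{\Gamma(\mu+\frac12)\Gamma(k-\ell-\mu-\frac12)}{\Gamma(k-\ell)} .$$
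The three arguments of $\Gamma$ have positive real part, so the quotient is not zero. Consequently
$$\pa_\xi^k\phi_\infty=\xi^{k_*-k}\Big(\re\big[\pi_kA''\xi^{\,i\im(\ell+\mu)}\big]+o(1)\Big),\qquad A''\ne0 .$$
If $p>p_{JL}$, the expression in square brackets is a real constant. If $p<p_{JL}$, then $\im(\ell+\mu)=(1-\nu)\im\mu\ne0$, so its real part equals $|\pi_kA''|$ along a sequence $\xi\to0$. In both cases \eqref{bounded} forces $\pi_k=0$. So $\ell=\nu\alpha$ is an integer. In particular $\alpha$ is real, which means $p>p_{JL}$, and $\ell>\alpha$ because $\nu>1$.\qed

\appendix

\section{Properties of the stationary state}\label{app:Q}

The asymptotics of $Q$ come from the classical Emden--Fowler phase plane analysis, see \cite{JL}. For $p>p_{JL}$, the statement $A\ne0$ amounts to the nonvanishing of the second term in the expansion of $Q$, for which see \cite[Appendix A]{C}. We include a proof covering the whole range \eqref{super}.

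\begin{proof}[Proof of Lemma \ref{lem:Q}]
\underline{Step 1:} \emph{Decay.} As long as it is positive, $V:=y^mQ$ solves
$$D^2V+bDV-c_\infty^{p-1}V+V^p=0,\qquad D=y\pa_y,$$
which is autonomous in $\log y$. The energy
$$\mathcal E:=\tfrac12(DV)^2-\tfrac12c_\infty^{p-1}V^2+\tfrac1{p+1}V^{p+1}$$
tends to $0$ as $y\to0$ and satisfies $D\mathcal E=-b(DV)^2$. As $b>0$ and $DV>0$ near $0$, $\mathcal E$ is negative and nonincreasing. So for $y\ge y_0>0$ the orbit $(V,DV)$ stays in a compact subset of $\{V>0\}$. By LaSalle's principle it converges to $(c_\infty,0)$. In particular $Q\simeq(1+y)^{-m}$, and $Q$ decreases because $(y^{d-1}Q')'=-y^{d-1}Q^p$.

The eigenvalues at $(c_\infty,0)$ are $-\frac b2\pm\mu$. Hence $|W|+|DW|=O(y^{-a'})$ at infinity for every $a'<\re\alpha$, which suffices when $p=p_{JL}$. If $\mu\ne0$, take $a'>a/2$. Then $N(W)=O(y^{-2a'})$, and variation of constants gives $|W|+|DW|=O(y^{-a})$. The bounds on higher derivatives follow from the equation.

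\underline{Step 2:} \emph{Nonvanishing of $A$.} If $p>p_{JL}$, then $\alpha$ is real. By strict convexity $N(W)\ge0$ and $N(W)\not\equiv0$, so $A>0$.

If $p<p_{JL}$, the equation reads $(D+\alpha)(D+\overline\alpha)W=-N(W)$. Let $Z:=y^\alpha(D+\overline\alpha)W$. Then $DZ=-y^\alpha N(W)$ and $Z\to0$ at $y=0$, so $Z\to-A$ at infinity. Since $W$ is real, $|Z|\ge|\im\alpha|\,y^a|W|$. Thus $|DZ|\lesssim|W||Z|$, with $\int_1^\infty|W|\frac{dy}y<\infty$. If $A$ were zero, Gronwall's lemma from infinity would give $Z=0$, and so $W=0$, on $[1,\infty)$. By uniqueness for the differential equation $W$ would vanish identically, which contradicts $W(0)=-c_\infty$.
\end{proof}

\section{Speeds of infinite order}

\begin{lemma}[Flat monotone functions]\label{lem:flat}
Let $\la\in C^\infty([0,\infty))$ be nonincreasing, positive on $[0,T)$ and zero on $[T,\infty)$. Then $\la$ is admissible of order $\infty$. Moreover, for any positive continuous $\omega$ on $[0,T)$, there is such a function with $\la\le\omega$.
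\end{lemma}

\begin{proof}
For $n>j$, the Landau--Kolmogorov inequality on the half line $[t,\infty)$ and monotonicity give
$$|\la^{(j)}(t)|\le C_n\,\la(t)^{1-\frac jn}\,\|\la^{(n)}\|_{L^\infty}^{\frac jn} .$$
Since $\la$ is bounded, taking $n\ge\nu$ yields \eqref{adm}.

For the second claim let $T_n=(1-2^{-n})T$, $n\ge1$. Choose smooth nonincreasing functions $f_n\ge0$ on $[0,\infty)$ which are positive exactly on $[0,T_n)$ and satisfy $\|f_n\|_{C^n}\le2^{-n}\min(1,\min_{[0,T_n]}\omega)$. Then $\la=\sum_nf_n$ has the required properties.
\end{proof}

\end{document}
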